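# Planted Instances Determine the Query Complexity of Submodular Maximization under Every Constraint

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the number of oracle queries needed to maximize a non-negative submodular function, monotone or not, subject to an arbitrary independence system. The standard lower bounds plant a good solution in a reference instance so that no fixed query is likely to notice it. We show that this method is complete. For every known constraint and every ratio $\alpha$, if the best planted lower bound for $\alpha$ is $q$, then ratio $\alpha-\epsilon$ is attainable with $\mathrm{poly}(n/\epsilon)\cdot q$ queries. The same holds for a constraint hidden behind an independence oracle, provided it comes from a class with $2^{\mathrm{poly}(n)}$ members.

Up to the same losses, it follows that quantum queries give at most a quadratic speedup. Under a known constraint, it also follows that finding a solution is no harder than estimating the optimum, even with the help of an all-powerful prover. Finally, we construct a planting which shows that beating $583/1024<0.57$ for monotone maximization over two partition matroids takes $\tilde\Omega(n^2)$ queries. Our upper bounds concern queries, not running time.

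## 1 Introduction

Submodular maximization models selection problems with diminishing returns, such as sensor placement, summarization and influence maximization. The objective is usually available only through an oracle. The basic question for each constraint is therefore which ratio can be bought with how many queries.

For one matroid, much of the answer is known. The optimal monotone ratio is $1-1/e$ [5, 21], and $1-1/e-\epsilon$ needs only nearly linearly many queries [25]. For non-monotone functions, Han, Cao, Cui and Wu [15] obtained $1/4-\epsilon$ deterministically in nearly linear time. The optimal ratio is now known to lie between $4/9$ and about $0.4704$ [2, 10], and the corresponding threshold for down-closed convex constraints is the subject of [27].

These results use the exchange properties of matroids or the convexity of the feasible region. For two matroids, for matchings, or for a given $p$-set system, algorithms and lower bounds have been sought separately, with no reason to expect them to meet.

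The classical lower bounds [8, 21, 26] share one form. They fix a reference instance with a small optimum. They then give a random instance with a large optimum that agrees with the reference on each fixed query with probability at least $1-1/q$. We call this a *planting*, and write $P_\alpha$ for the best $q$ available against ratio $\alpha$. For general query problems this method can be very weak, because it does not capture difficulties such as following a long chain of clues.

In this paper, we prove that submodular maximization has no other source of query complexity. If $R_\alpha$ denotes the randomized query complexity of ratio $\alpha$, then under every known constraint
$$
R_\alpha\ge \tfrac23P_\alpha-1
\qquad\text{and}\qquad
R_{\alpha-\epsilon}\le \mathrm{poly}(n/\epsilon)\cdot P_\alpha .
$$
The polynomial depends on neither the constraint nor $\alpha$. The dependence on $P_\alpha$ is linear, so the statement is also sharp in the exponential regime. Since plantings also defeat much stronger models of computation, any algorithm in those models yields an ordinary randomized algorithm. Table 1 lists these consequences.

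**Table 1: Ordinary queries that suffice to find an $(\alpha-\epsilon)$-approximate solution under a known constraint**

| Assumption at ratio $\alpha$ | Queries, up to $\mathrm{poly}(n/\epsilon)$ | Result |
|---|---|---|
| No planting has $q>T$ | $T$ | Theorem 2 |
| A $T$-query quantum algorithm exists | $T^2$ | Corollary 1 |
| The optimum can be estimated with $T$ queries | $T$ | Corollary 2 |
| An upper bound on the optimum can be proved to a $T$-query verifier | $T$ | Corollary 2 |
| The same, with a quantum verifier | $T^2$ | Corollary 2 |

Our approach is a "plant or learn" dichotomy. Given a distribution of instances, we average the objective over all instances with the same optimal solution. If a few queries tell these averages apart, their answers reveal information about the optimal solution, which has only $n$ bits. Otherwise, most of the averages are close to one reference function on each fixed query. We make them *exactly* equal to it wherever they are close, and restore submodularity with a small concave term. The result is a planting.

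We also use a planting to study the nearly linear regime of [15]. For monotone functions over two partition matroids, any ratio above $583/1024$ requires $\tilde\Omega(n^2)$ queries. Thus the nearly linear $1-1/e-\epsilon$ guarantee for one matroid does not extend to two.

### 1.1 Related Work

Planted lower bounds go back to Nemhauser and Wolsey [21] and Feige, Mirrokni and Vondrák [8]. Vondrák's symmetry gap [26] is a general recipe for constructing them. Jiang et al. [16] observed that exact agreement with a reference function also gives quantum lower bounds, and proved such bounds for unconstrained and cardinality-constrained maximization. Our Lemma 1 is this standard direction. Our contribution is the converse.

For two matroids, local search gives ratio $1/2-\epsilon$ for monotone functions [19]. For $p$ matroids, Singer and Thiery [24] obtain factor $p/2+o(p)$, and Hajiaghayi and Mittal [14] determine the factor $p/4+o(p)$ for linear objectives. Feldman, Harshaw and Karbasi [9] study $p$-extendible and $p$-set systems. Each of these results concerns the worst case over a particular class, whereas our theorem applies to every individual constraint.

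The quantity $P_\alpha$ is a version of fractional block sensitivity [1, 13]. Measuring progress by information about the optimal decision is due to Russo and Van Roy [23]. Passing from priors to the worst case by minimax duality follows [4, 18]. The dichotomy between learning and a hard family around a reference model underlies the decision-estimation coefficient of Foster et al. [11, 12].

That theory takes convex combinations of *observation distributions*. Applied here, it produces noisy oracles, and hardness for a noisy oracle does not by itself imply hardness for an exact one. Lemmas 2 and 3 close this gap. Repairing submodularity by a concave term is an idea we take from [26].

## 2 Preliminaries

Let $\mathcal N$ be a ground set of size $n$. A function $f$ is submodular if
$$f(X+a+b)-f(X+a)-f(X+b)+f(X)\le0$$
for all $X\subseteq\mathcal N$ and distinct $a,b\notin X$. Throughout, $\mathcal K$ is either the class of non-negative submodular functions or its monotone subclass. One may also require $f(\emptyset)=0$. In each case $\mathcal K$ is a convex cone.

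An independence system is a down-closed family $\mathcal I\subseteq 2^{\mathcal N}$ containing $\emptyset$. Fix a non-empty class $\mathcal C$ of independence systems and put
$$\Lambda=n+\ln|\mathcal C|.$$
A *known constraint* is the case $|\mathcal C|=1$.

An *instance* is a pair $I=(f,\mathcal I)\in\mathcal K\times\mathcal C$. A query $X\subseteq \mathcal N$ returns $I[X]=(f(X),\mathbf 1_{\mathcal I}(X))$. We write
$$\mathrm{val}_I(S)=f(S)\,\mathbf 1_{\mathcal I}(S),\qquad \mathrm{OPT}(I)=\max_{S\in\mathcal I}f(S).$$

For $0<\alpha\le1$, let $R_\alpha$ be the least worst-case number of queries of a randomized algorithm that, on every instance, returns $S\in\mathcal I$ with $f(S)\ge\alpha\,\mathrm{OPT}(I)$ with probability at least $2/3$. Computation between queries is unrestricted.

Define $Q_\alpha$ in the same way for quantum algorithms. A quantum query applies $\sum_X|X\rangle\langle X|\otimes V_{I[X]}$ or its inverse, where $V_a$ is any fixed unitary encoding of the answer $a$.

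**Definition 1.** An *$(\alpha,q)$-planting* consists of a reference pair $J=(g,\mathcal J)$, where $g\in\mathcal K$ and $\mathcal J$ is any independence system, and a finitely supported random instance $I$, such that:

1. $\mathrm{OPT}(J)<\alpha\,\mathrm{OPT}(I)$ with probability one.
2. $\Pr\big[I[X]\ne J[X]\big]\le1/q$ for every $X\subseteq\mathcal N$.

Let $P_\alpha$ be the supremum of the $q\ge1$ for which such a planting exists.

Every planted instance differs from $J$ at its own optimal solution, so $1\le P_\alpha\le2^n$. If $\mathcal C=\{\mathcal I\}$ and $q>1$, then condition 2 forces $\mathcal J=\mathcal I$, and the reference is itself an instance.

**Lemma 1.** *Fix an $(\alpha,q)$-planting and an algorithm making $T$ queries. When $J$ is replaced by the random instance $I$, the probability of any fixed set of outputs changes by at most $T/q$ if the algorithm is classical, and by at most $2T/\sqrt q$ if it is quantum. Moreover,*
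$$P_\alpha\le\tfrac32(R_\alpha+1),\qquad P_\alpha\le\tfrac32(2Q_\alpha+1)^2 .$$

The proof is in Appendix A.

Entropy is measured in nats. We use Pinsker's inequality in the following form: if a $[0,1]$-valued function has means differing by $d$ under two distributions, then their relative entropy is at least $2d^2$.

## 3 The PlantOrLearn Algorithm

In this section, the instance is drawn from a known, finitely supported prior $\pi$, and every function in its support satisfies $0\le f\le n$. We call such instances *bounded*. Section 4 removes both assumptions.

Given $0<\eta<1$, set
$$
\delta=\frac{\eta}{2n^2},\qquad \rho=\frac\eta n,\qquad \kappa=\frac{\eta^3}{8n^7},\qquad
K=\Big\lceil\frac{\Lambda}{\rho\kappa}\Big\rceil,\qquad q=\lfloor P_\alpha\rfloor+1 .
$$

The algorithm cannot afford to learn $f$, whose description may be exponentially long. It measures progress only on a short label.

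**Definition 2.** The *label* of $I=(f,\mathcal I)$ is $Z=(\mathcal I,O)$, where $O$ is the lexicographically first optimal solution. For a distribution of instances and a label $z=(\mathcal I_z,O_z)$ of positive probability, define
$$
g(X)=\mathbb E f(X),\qquad f_z(X)=\mathbb E[f(X)\mid Z=z],\qquad
\mathcal J=\{X:\Pr[X\in\mathcal I]>\tfrac12\}.
$$
A set $X$ *exposes* $z$ if $|f_z(X)-g(X)|>\delta$ or $\mathbf 1_{\mathcal I_z}(X)\ne\mathbf 1_{\mathcal J}(X)$. A family of sets exposes $z$ if one of its members does.

By convexity, $g$ and all the $f_z$ belong to $\mathcal K$. The family $\mathcal J$ is an independence system. There are at most $|\mathcal C|2^n$ labels, so $H(Z)\le\Lambda$.

> **Algorithm 1:** $\mathsf{PlantOrLearn}(\pi,\alpha,\eta)$
>
> 1. Repeat $K$ times:
>    1. If some $S$ has $\mathbb E_\pi\mathrm{val}_I(S)\ge\alpha\,\mathbb E_\pi\mathrm{OPT}(I)-6\eta$, return $S$.
>    2. Choose a family $\mathcal B$ of at most $q$ sets that exposes labels of total $\pi$-probability at least $\rho$.
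>    3. Query each $X\in\mathcal B$. Record $\mathbf 1_{\mathcal I}(X)$ and the value $\tilde f(X)$ obtained by rounding $f(X)$ down to a multiple of $\delta/2$.
>    4. Condition $\pi$ on the recorded answers.
> 2. Return $\emptyset$.

The main task is to show that the family $\mathcal B$ exists. We first need a way to turn approximate agreement into exact agreement without leaving $\mathcal K$.

**Lemma 2.** *Let $h(X)=\eta|X|(2n-|X|)/n^2$, so that $0\le h\le\eta$. For $f,g\in\mathcal K$, define*
$$
f^g(X)=\begin{cases}g(X)&\text{if }|f(X)-g(X)|\le\delta,\\ f(X)&\text{otherwise.}\end{cases}
$$
*Then $f^g+h$ and $g+h$ belong to $\mathcal K$, and $f^g+h\ge f-\eta$.*

**Proof.** Every second difference of $h$ equals $-2\eta/n^2=-4\delta$. Every marginal gain of $h$ is at least $\eta/n^2=2\delta$. In particular $h\in\mathcal K$, and hence $g+h\in\mathcal K$.

We have $|f^g-f|\le\delta$ everywhere. So every second difference of $f^g$ is at most $4\delta$, and $f^g+h$ is submodular. If $f$ is monotone, every marginal gain of $f^g$ is at least $-2\delta$, and $f^g+h$ is monotone.

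Each value $f^g(X)$ is either $f(X)$ or $g(X)$. This gives non-negativity, and it preserves the value $0$ at $\emptyset$ when that is required. The last claim follows from $\delta\le\eta$. $\square$

**Lemma 3.** *If Algorithm 1 does not return in Step 1.1, then the family required in Step 1.2 exists.*

**Proof.** All probabilities refer to the current distribution $\pi$. Start with $\mathcal B=\emptyset$. While the exposed labels have probability less than $\rho$, add a set that exposes new labels of probability more than $\rho/q$, if such a set exists. At most $q$ sets are added.

Suppose that the process ends with exposed probability less than $\rho$, and let $U$ be the set of unexposed labels. Then
$$
\Pr[Z\notin U]<\rho,\qquad \Pr[Z\in U\text{ and }X\text{ exposes }Z]\le\rho/q\quad\text{for every }X. \tag{1}
$$
We will construct an $(\alpha,q)$-planting, contradicting $q>P_\alpha$.

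*The reference has a small optimum.* Let $S\in\mathcal J$. Every label with $S\notin\mathcal I_z$ is exposed by $S$, so (1) gives $\Pr[S\notin\mathcal I]\le2\rho$. As $f\le n$, we get
$$g(S)\le\mathbb E\,\mathrm{val}_I(S)+2\eta.$$
Put $v=\max_{S\in\mathcal J}g(S)$. Since Step 1.1 did not return,
$$
v<\alpha\,\mathbb E\,\mathrm{OPT}(I)-4\eta. \tag{2}
$$

*Many unexposed labels have a large optimum.* Let
$$G=\{z\in U:\alpha f_z(O_z)>v+2\eta\}.$$
The label determines the optimal solution, so $\mathbb E\,\mathrm{OPT}(I)=\mathbb E f_Z(O_Z)$. We bound $\alpha f_z(O_z)$ by $v+2\eta$ on $U\setminus G$ and by $n$ elsewhere. This gives
$$
\alpha\,\mathbb E\,\mathrm{OPT}(I)\le v+2\eta+n\big(\rho+\Pr[Z\in G]\big)=v+3\eta+n\Pr[Z\in G].
$$
Together with (2), this yields $\Pr[Z\in G]>\rho$.

*The planting.* Draw $z$ from the distribution of $Z$ conditioned on $G$, and set
$$
J=(g+h,\mathcal J),\qquad I_z=(f_z^{\,g}+h,\mathcal I_z).
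$$
By Lemma 2, $I_z$ is an instance, and
$$
\alpha\,\mathrm{OPT}(I_z)\ge\alpha f_z(O_z)-\eta>v+\eta\ge\mathrm{OPT}(J).
$$
Furthermore, $I_z[X]\ne J[X]$ only if $X$ exposes $z$. By (1), this has probability at most $(\rho/q)/\Pr[Z\in G]<1/q$. Both conditions of Definition 1 hold, which is the desired contradiction. $\square$

The next lemma shows that each batch reveals information about the label, however much irrelevant information its answers also contain.

**Lemma 4.** *Let $A$ be the record made in Step 1.3. Under the current distribution, $H(Z)-H(Z\mid A)\ge\kappa$.*

**Proof.** Let $z$ be exposed by some $X\in\mathcal B$. We find a $[0,1]$-valued function of $A$ whose mean changes by at least $\delta/(2n)$ when we condition on $Z=z$.

If $|f_z(X)-g(X)|>\delta$, take $\tilde f(X)/n$. This works because $0\le f(X)-\tilde f(X)<\delta/2$. Otherwise take $\mathbf 1_{\mathcal I}(X)$, whose mean changes by at least $1/2$ by the definition of $\mathcal J$.

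The exposed labels have probability at least $\rho$. By Pinsker's inequality,
$$
H(Z)-H(Z\mid A)=\sum_z\Pr[Z=z]\,D\big(A|_{Z=z}\,\big\|\,A\big)\ge2\rho\Big(\frac{\delta}{2n}\Big)^2=\kappa.\qquad\square
$$

We can now bound the performance of the algorithm.

**Theorem 1.** *For every finitely supported prior on bounded instances, the deterministic algorithm $\mathsf{PlantOrLearn}$ uses at most $K$ rounds of at most $q$ queries each. Its output $S$ satisfies*
$$\mathbb E\,\mathrm{val}_I(S)\ge\alpha\,\mathbb E\,\mathrm{OPT}(I)-7\eta.$$

**Proof.** The algorithm is well defined by Lemma 3. Let $p_t$ be the probability that it queries a $t$-th batch, so that $p_1\ge\dots\ge p_K$. Apply Lemma 4 conditionally on each history and use the chain rule for entropy. This gives
$$\kappa\sum_{t=1}^Kp_t\le H(Z)\le\Lambda.$$
Hence $p_K\le\Lambda/(\kappa K)\le\rho$.

Conditioned on any history that ends in Step 1.1, the mean of $\mathrm{val}_I(S)-\alpha\,\mathrm{OPT}(I)$ is at least $-6\eta$. Step 2 is reached with probability at most $\rho$, and there the same quantity is at least $-n$. Its overall mean is therefore at least $-6\eta-n\rho=-7\eta$. $\square$

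## 4 The PlantOrLearnMix Algorithm

We now remove the prior. A *strategy* is a deterministic procedure for bounded instances that uses at most $K$ rounds of at most $q$ queries, sees only the rounded records of Step 1.3, and outputs a subset of $\mathcal N$. Only finitely many records are possible, so there are finitely many strategies.

**Lemma 5.** *There is a distribution $\sigma$ over strategies such that, on every bounded instance $I$, the output satisfies $\mathbb E_\sigma\mathrm{val}_I(S)\ge\alpha\,\mathrm{OPT}(I)-7\eta$.*

**Proof.** For each $I$, the distributions satisfying this inequality form a closed subset of a finite-dimensional simplex. By Theorem 1 and the minimax theorem, any finitely many of these subsets have a common point. By compactness, all of them do. $\square$

To make an arbitrary instance bounded, we discard the infeasible singletons and rescale.

> **Algorithm 2:** $\mathsf{PlantOrLearnMix}(\alpha,\epsilon)$
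>
> 1. Query $\emptyset$ and all singletons. Let $\mathcal N'=\{e:\{e\}\in\mathcal I\}$, and let $\tau$ be the largest of $f(\emptyset)$ and the values $f(\{e\})$ with $e\in\mathcal N'$.
> 2. If $\tau=0$, return $\emptyset$. Otherwise let $\hat f(X)=f(X\cap\mathcal N')/\tau$.
> 3. With $\eta=\epsilon/14$, draw $\lceil4/\epsilon\rceil$ independent strategies from $\sigma$, and run them in parallel on $(\hat f,\mathcal I)$.
> 4. Query their outputs. Return the best independent output, or $\emptyset$ if there is none.

**Theorem 2.** *For every class $\mathcal C$ and all $0<\epsilon<\alpha\le1$,*
$$
R_\alpha\ge\tfrac23P_\alpha-1,\qquad R_{\alpha-\epsilon}=O\big(n^8\Lambda\,\epsilon^{-5}\cdot P_\alpha\big).
$$
*The upper bound is attained by $\mathsf{PlantOrLearnMix}$ in $O(n^8\Lambda\epsilon^{-4})$ adaptive rounds. The implied constants are absolute.*

**Proof.** The lower bound is part of Lemma 1.

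For the upper bound, recall that a non-negative submodular function is subadditive. Hence $f(X)\le n\tau$ for every $X\subseteq\mathcal N'$, and every independent set lies in $\mathcal N'$. If $\tau=0$, then $\emptyset$ is optimal.

Otherwise $\hat I=(\hat f,\mathcal I)$ is a bounded instance with $\mathrm{OPT}(\hat I)\ge1$, and it has the same approximation ratios as $I$. A query $X$ to $\hat I$ is answered by querying $X\cap\mathcal N'$, since $X\not\subseteq\mathcal N'$ implies $X\notin\mathcal I$.

Consider one run in Step 3, and let $Y=\mathrm{val}_{\hat I}(S)/\mathrm{OPT}(\hat I)\in[0,1]$. Lemma 5 gives $\mathbb EY\ge\alpha-\epsilon/2$, so
$$\Pr[Y\ge\alpha-\epsilon]\ge\epsilon/2.$$
On this event $Y>0$, so $S$ is independent. All the runs fail with probability at most $e^{-2}<1/3$.

The algorithm makes at most $n+1+\lceil4/\epsilon\rceil(Kq+1)$ queries in $K+2$ rounds. Finally, $K=O(n^8\Lambda\epsilon^{-4})$ and $q\le2P_\alpha$. $\square$

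For a known constraint, $\Lambda=n$. The overhead is also polynomial for an unknown intersection of $p\le\mathrm{poly}(n)$ representable matroids, over arbitrary fields. This follows from Nelson's theorem that there are at most $2^{n^3/4}$ representable matroids on $n\ge12$ elements [20].

For larger classes, such as all $p$-set systems, we can apply Theorem 2 to each member separately. It then determines the number of *value* queries when independence queries are free.

The number of rounds does not depend on $P_\alpha$. So even an algorithm that makes exponentially many queries can be replaced by one with $\mathrm{poly}(\Lambda/\epsilon)$ rounds, losing $\epsilon$ in the ratio and a $\mathrm{poly}(\Lambda/\epsilon)$ factor in queries.

**Extensions:** Some algorithms, including those of [15], evaluate $f$ only on independent sets. For a known constraint $\mathcal I$, Theorem 2 also holds in this restricted model. Take $\mathcal J=\mathcal I$, and let $X$ range only over $\mathcal I$ in condition 2 of Definition 1 and in the definition of exposure. The proofs are unchanged. Step 4 simply skips the dependent outputs.

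## 5 Applications

### 5.1 Quantum Algorithms

Combining Lemma 1 with Theorem 2 gives the following.

**Corollary 1.** *For every class $\mathcal C$ and all $0<\epsilon<\alpha\le1$,*
$$R_{\alpha-\epsilon}=O\big(n^8\Lambda\,\epsilon^{-5}(Q_\alpha+1)^2\big).$$
*In particular, for any sequence of classes with $\ln|\mathcal C_n|\le\mathrm{poly}(n)$,*
$$
\sup\{\alpha:R_\alpha\le\mathrm{poly}(n)\}=\sup\{\alpha:Q_\alpha\le\mathrm{poly}(n)\}=\sup\{\alpha:P_\alpha\le\mathrm{poly}(n)\}.
$$

The exponent $2$ cannot be lowered. Take monotone functions and a partition matroid with $\ell$ parts, each of size $L$ and capacity one. Let $g(X)=1-2^{-|X|}$, and obtain $f$ by adding $2^{-\ell-2}$ to the value of one uniformly random base.

Every monotonicity or submodularity inequality involving that base has slack at least $2^{-\ell-2}$ under $g$, so $f\in\mathcal K$. Thus $R_\alpha=\Omega(L^\ell)$ for some $\alpha<1$ depending only on $\ell$. With the usual oracle that writes values into a register, quantum maximum finding [6] solves the problem with $O(L^{\ell/2})$ queries. Here $\ell$ can be any constant.

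### 5.2 Estimation and Certificates

Fix a known constraint. In an *$\alpha$-certification protocol*, a verifier with oracle access to $f$ interacts with an untrusted prover, and then either rejects or outputs a number $u$. Communication and computation are unrestricted. For every $f\in\mathcal K$ we require:

1. Some prover makes the verifier output $u\le\mathrm{OPT}/\alpha$ with probability at least $2/3$.
2. No prover makes it output $u<\mathrm{OPT}$ with probability more than $1/3$.

An estimator that returns $v\in[\alpha\,\mathrm{OPT},\mathrm{OPT}]$ with probability at least $2/3$ is such a protocol, with $u=v/\alpha$ and no prover.

**Corollary 2.** *If there is an $\alpha$-certification protocol whose verifier makes $T$ queries, then $R_{\alpha-\epsilon}=O(n^9\epsilon^{-5}(T+1))$. If the protocol is quantum, then $R_{\alpha-\epsilon}=O(n^9\epsilon^{-5}(T+1)^2)$.*

**Proof.** Take an $(\alpha,q)$-planting with $q>1$. Its reference $J$ is an instance, so we may fix the honest prover for $J$. This prover and the verifier together form a $T$-query algorithm.

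The event $u\le\mathrm{OPT}(J)/\alpha$ has probability at least $2/3$ on $J$. On a planted instance $I$ it implies $u<\mathrm{OPT}(I)$, so there it has probability at most $1/3$. Lemma 1 gives $q\le3T$ in the classical case and $q\le36T^2$ in the quantum case. Now apply Theorem 2. $\square$

For example, suppose that each $f$ has polynomially many values that imply, within $\mathcal K$, an upper bound of $\mathrm{OPT}/\alpha$. The prover can name the corresponding sets. So the mere existence of such certificates yields a polynomial-query algorithm with ratio $\alpha-\epsilon$. By contrast, estimation and approximation can differ for general optimization problems, under complexity assumptions [7].

### 5.3 Two Matroids in Subquadratic Time

The matchings of a bipartite multigraph are the common independent sets of two partition matroids. The following planting hides its solution twice. It hides *which parallel edges* are used, in the manner of [21]. It also hides *which perfect matching* of each cycle is used, in the manner of [8, 26]. On short cycles the two losses compound.

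**Theorem 3.** *Fix $583/1024<\alpha\le1$. For infinitely many $n$, there is a known bipartite multigraph with $n$ edges on which $\alpha$-approximate monotone submodular maximization over matchings requires $\Omega_\alpha(n^2/\log^5n)$ randomized value queries.*

**Proof.** Choose constants $\theta,\eta\in(0,1)$ such that
$$
583/1024+\eta<\alpha(1-\theta/2-\eta). \tag{3}
$$
For large $L$, let $m=\lceil4\theta^{-2}\ln L\rceil$. Take $m$ disjoint cycles of length eight and replace each edge by $L$ parallel copies, so that $n=8mL$. A *side* of a cycle is the set of the $4L$ copies of the edges in one of its two perfect matchings.

*The reference.* Put $\varphi(j)=1-(3/4)^j$, and define
$$
u(X)=\frac1{2m}\sum_{\text{sides }E}\varphi(|X\cap E|),\qquad g=2u-u^2.
$$
The function $g$ is monotone and submodular.

A matching that uses only one side of a cycle contributes at most $\varphi(4)=175/256$ to the sum. A matching that uses both sides has at most three edges in that cycle, and contributes at most $\varphi(2)+\varphi(1)=176/256$. Hence $u\le11/32$ and $g\le583/1024$ on every matching.

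*The planted function.* Independently in each cycle, mark a uniformly random side. For each of its four edges, choose a uniformly random copy. The chosen copies form a matching $O$.

If $X$ contains $a$ chosen copies and $b$ other copies from a marked side $E$, let
$$\psi_E(X)=1-(3/4)^b(1-a/4).$$
Define
$$
s(X)=\frac1m\sum_{E\text{ marked}}\psi_E(X),\qquad t(X)=\frac1m\sum_{E\text{ unmarked}}\varphi(|X\cap E|),
$$
and let $f(X)=F(s(X),t(X))$, where
$$
F(s,t)=s+t-\tfrac14(s+t)^2+\tfrac14\big(\max\{|s-t|-\theta,0\}\big)^2 .
$$
Then $f(O)=F(1,0)\ge1-\theta/2$.

Lemma 6 in Appendix A shows that $f$ is monotone and submodular. It also shows that, for every fixed $X$,
$$\Pr\big[|f(X)-g(X)|>\delta\big]=O_\alpha(\log^5n/n^2),\qquad\text{where }\delta=\eta/(2n^2).$$
By Lemma 2 and (3), the reference $g+h$ and the random function $f^g+h$ form a planting with $q=\Omega_\alpha(n^2/\log^5n)$. Lemma 1 completes the proof. $\square$

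## 6 Conclusion and Discussion

We have shown that plantings determine the query complexity of submodular maximization under every known independence system, up to a fixed polynomial factor and an $\epsilon$ loss in the ratio. The proof uses no exchange property of the constraint. It uses two facts about the objective: submodularity is preserved by averaging, and inverse-polynomial violations of it can be repaired cheaply.

The result has clear limits.

- The worst-case algorithm is randomized, and its computation between queries is not efficient. Efficiency cannot be expected in this generality, since a linear objective takes only $n+1$ queries to learn but can be NP-hard to approximate [17].
- The overhead, which we have not optimized, is too large to distinguish linear from quadratic query complexity.
- The theorem does not give a polynomial overhead in independence queries for classes as large as all intersections of two matroids.
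- It characterizes optimal ratios without evaluating them. In particular, we do not determine the numerical threshold for two matroids.

## Appendix A: Missing Proofs

### A.1 Proof of Lemma 1

Let $D_I=\{X:I[X]\ne J[X]\}$. Every $\alpha$-approximate solution of $I$ lies in $D_I$, because an independent set of $I$ outside $D_I$ has value at most $\mathrm{OPT}(J)$. If $J$ is not an instance, we still run the algorithm on it and stop after $T$ queries.

*Classical algorithms.* Fix the random choices of the algorithm. Its run on $J$ determines at most $T$ queries and one output. The run on $I$ is identical unless one of these queries lies in $D_I$, which has probability at most $T/q$. This proves the first claim.

To succeed on $I$, one of these queries or the output must lie in $D_I$. Hence $2/3\le(T+1)/q$, which gives the bound on $R_\alpha$.

*Quantum algorithms.* We use the hybrid argument of [3]. Defer all measurements. Let $\psi_t$ be the state before the $t$-th query on $J$, and let $\psi^I$ and $\psi^J$ be the final states. Let $\Pi_I$ project the query register onto the sets in $D_I$. For every fixed unit vector $\psi$, condition 2 of Definition 1 and Jensen's inequality give $\mathbb E\|\Pi_I\psi\|\le1/\sqrt q$.

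The two oracles agree on the kernel of $\Pi_I$. Replacing the queries one at a time therefore gives
$$
\mathbb E\|\psi^I-\psi^J\|\le2\sum_{t=1}^T\mathbb E\|\Pi_I\psi_t\|\le2T/\sqrt q .
$$
The Euclidean distance between unit vectors bounds the change in the probability of any measurement event. This proves the first claim.

We may assume that the output is placed in the query register. Success on $I$ then requires $\|\Pi_I\psi^I\|\ge\sqrt{2/3}$. So
$$
\sqrt{2/3}\le\mathbb E\|\Pi_I\psi^J\|+\mathbb E\|\psi^I-\psi^J\|\le(2T+1)/\sqrt q ,
$$
which gives the bound on $Q_\alpha$. $\square$

### A.2 The Planted Function of Theorem 3

**Lemma 6.** *The function $f$ in the proof of Theorem 3 is non-negative, monotone and submodular. For every fixed $X$, we have $\Pr[|f(X)-g(X)|>\delta]=O_\alpha(\log^5n/n^2)$.*

**Proof.** *Submodularity.* The marginal gain of $\psi_E$ is $\frac14(3/4)^b$ for a chosen copy, and $\frac14(3/4)^b(1-a/4)$ for any other copy in $E$. Both are non-negative and non-increasing in $a$ and $b$. So $s$ and $t$ are monotone submodular functions with values in $[0,1]$, and each element affects only one of them.

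Let $c(d)=\mathrm{sgn}(d)\max\{|d|-\theta,0\}$. This function is non-decreasing and $1$-Lipschitz, with $|c(d)|\le|d|$. We have
$$
\partial_sF(s,t)=1-\tfrac12(s+t)+\tfrac12c(s-t).
$$
On $[0,1]^2$, this derivative lies in $[0,1]$ and is non-increasing in both variables. By symmetry, the same holds for $\partial_tF$.

If an element raises $s$ by $\Delta$, its marginal gain for $f$ is
$$\int_0^\Delta\partial_sF(s+w,t)\,dw.$$
Both $\Delta$ and the integrand are non-negative, and neither increases as $X$ grows. Elements that raise $t$ are handled in the same way. Thus $f$ is monotone and submodular, with $f(\emptyset)=0$.

*Agreement with the reference.* Fix $X$, and put
$$\bar s=\frac1m\sum_{E\text{ marked}}\varphi(|X\cap E|).$$
Then $\bar s+t=2u$. Also, $\bar s-t$ is an average of $m$ independent, mean-zero variables in $[-1,1]$. By Hoeffding's inequality [22],
$$\Pr[|\bar s-t|>\theta]\le2e^{-m\theta^2/2}\le2/L^2.$$
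Outside this event, $F(\bar s,t)=g(X)$, and so $|f(X)-g(X)|\le|s-\bar s|$.

Consider a marked side $E$, and let $j=|X\cap E|=a+b$. If $a\le1$, then $\psi_E(X)=\varphi(j)$. In all cases, $1-\psi_E(X)$ and $1-\varphi(j)$ both lie in $[0,(3/4)^{j-4}]$.

Let $j_0=4+\lceil\log_{4/3}(1/\delta)\rceil$. Then $|\psi_E(X)-\varphi(j)|>\delta$ requires both $j\le j_0$ and $a\ge2$. Given the marked sides, any two specified copies are both chosen with probability at most $1/L^2$. A union bound over pairs and cycles gives
$$\Pr[|s-\bar s|>\delta]\le mj_0^2/L^2.$$

The total failure probability is at most $(2+mj_0^2)/L^2$. Since $m$ and $j_0$ are $O_\alpha(\log n)$ and $L=n/(8m)$, this is $O_\alpha(\log^5n/n^2)$. $\square$
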